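\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.8cm,right=2.8cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PR}{\mathrm{P}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\crr}{cr}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\title{Exponential mixing of the geodesic flow on convex projective manifolds}
\author{Claude}
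\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the measure of maximal entropy of the geodesic flow of a compact, non-elementary, rank-one convex projective manifold is exponentially mixing, without assuming strict convexity. More generally, this holds for the Bowen--Margulis measure of every non-elementary rank-one convex projective manifold with a gap at infinity. We also show, with no compactness or gap assumption, that the biproximal unit tangent bundle of an irreducible convex projective manifold, if non-empty, is the support of an exponentially mixing probability measure.
\end{abstract}

\section{Introduction}

Let $V$ be a finite-dimensional real vector space, $\Omega\subset\PR(V)$ a properly convex open set, and $\Gamma$ a discrete subgroup of the group $\Aut(\Omega)$ of its projective automorphisms. The quotient $M=\Omega/\Gamma$ is a \emph{convex projective manifold} (an orbifold if $\Gamma$ has torsion, which we allow). Moving along projective lines, at unit speed for the Hilbert metric $d_\Omega$, defines the \emph{geodesic flow} $(\phi_t)_{t\in\R}$ on $T^1M=T^1\Omega/\Gamma$.

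For compact $M$, Benoist \cite{CD1} showed that this flow is Anosov if and only if $\Omega$ is strictly convex. In that case Delarue--Monclair--Sanders \cite{DMS} proved exponential mixing for all H\"older equilibrium states.

Without strict convexity, the known mixing results are qualitative. Bray \cite{Bray} obtained topological mixing for the compact $3$-manifolds described in \cite{CD4}. Blayac \cite[Th.\,1.2]{Bla} extended this to every strongly irreducible group $\Gamma$, on the \emph{biproximal unit tangent bundle} $T^1M_{bip}$. This is the set of vectors whose lifted geodesics have both endpoints in $\Lambda_\Gamma$, the closure of the set of attracting fixed points of proximal elements of $\Gamma$. Blayac--Zhu \cite{BZ} proved the same for non-elementary rank-one manifolds, and Blayac \cite{BlaPS} showed that the Bowen--Margulis measure of such a manifold is mixing when it is finite. Here $M$ is \emph{rank-one} \cite{Islam} if some element of $\Gamma$ translates a line of $\Omega$ whose endpoints are smooth and strongly extremal (see Section~\ref{ss:hilbert}), and it is then \emph{non-elementary} if $\Gamma$ is not virtually cyclic.

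In this paper we obtain an exponential rate of mixing in these settings.

\subsection{Main results}

We call a flow-invariant probability measure $m$ on $T^1M$ \emph{exponentially mixing} if there are $C,c>0$ such that, for all bounded Lipschitz functions $f_1,f_2$ on $T^1M$ and all $t\geq0$,
\[\Big|\int f_1\cdot (f_2\circ\phi_t)\,dm-\int f_1\,dm\int f_2\,dm\Big|\leq Ce^{-ct}\|f_1\|_{\Lip}\|f_2\|_{\Lip},\]
where $\|f\|_{\Lip}=\|f\|_\infty+\Lip(f)$. By approximation, the same then holds for bounded H\"older functions, with a rate depending on the exponent.

Our first theorem has no finiteness assumption of any kind. Recall that if the axis of a biproximal automorphism meets $\Omega$, then its endpoints are smooth \cite[Lem.\,3.1]{Bla}.

\begin{defi}\label{def:nondeg}
The group $\Gamma$ is \emph{non-degenerate} if it contains a biproximal element $g$ whose axis meets $\Omega$, and such that the tangent hyperplanes to $\partial\Omega$ at the two endpoints of the axis both have an infinite $\Gamma$-orbit.
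\end{defi}

\begin{thm}\label{thm:support}
Let $\Omega\subset\PR(V)$ be a properly convex open set, $\Gamma\subset\Aut(\Omega)$ a non-degenerate discrete subgroup, and $M=\Omega/\Gamma$. Then $T^1M_{bip}$ is the support of an exponentially mixing probability measure. This applies in particular when $\Gamma$ is strongly irreducible and $T^1M_{bip}\neq\emptyset$, and when $M$ is rank-one and non-elementary.
\end{thm}

A flow is topologically mixing on the support of a mixing measure, so Theorem~\ref{thm:support} contains the topological mixing theorems of \cite{Bla,BZ}. The measure it provides is not canonical. Our second theorem is about the canonical one, the Bowen--Margulis measure.

For $o\in\Omega$, write $|\gamma|=d_\Omega(o,\gamma o)$, and let $\delta$ be the abscissa of convergence of $\sum_{\gamma\in\Gamma} e^{-s|\gamma|}$. The group is \emph{divergent} if this series diverges at $s=\delta$. The following condition is a form of the strong positive recurrence of Schapira--Tapie \cite{ST} and of the statistical convex cocompactness of Yang \cite{Yang}.

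\begin{defi}\label{def:gap}
For $R>0$, let $\Gamma_R$ be the set of $\gamma\in\Gamma$ for which there are points $x\in\overline B(o,R)$ and $y\in\overline B(\gamma o,R)$, both in the convex hull of $\Gamma o$, such that $[x,y]\smallsetminus\{x,y\}$ does not meet $\Gamma\cdot\overline B(o,R)$. We say that $M$ has a \emph{gap at infinity} if $\sum_{\gamma\in\Gamma_R}e^{-(\delta-\kappa)|\gamma|}<\infty$ for some $o\in\Omega$ and some $R,\kappa>0$.
\end{defi}

\begin{thm}\label{thm:BM}
Let $M=\Omega/\Gamma$ be a non-elementary rank-one convex projective manifold with a gap at infinity. Then $\Gamma$ is divergent, the Bowen--Margulis measure is finite, and, once normalised, it is exponentially mixing.
\end{thm}

If $\Gamma$ acts cocompactly on a non-empty convex subset of $\Omega$, then $\Gamma_R$ is finite for $o$ in this subset and $R$ large. This covers compact manifolds, and convex cocompact ones in the sense of \cite{DGK}. For these, the Bowen--Margulis measure is the unique measure of maximal entropy on the set of vectors whose geodesic stays in the convex core \cite[Th.\,1.3]{BlaPS}.

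\begin{cor}\label{cor:compact}
The measure of maximal entropy of a compact, or convex cocompact, non-elementary rank-one convex projective manifold is exponentially mixing.
\end{cor}

By Zimmer's rigidity theorem \cite{Zimmer}, Corollary~\ref{cor:compact} applies to every irreducible compact convex projective manifold which is not a quotient of a higher-rank symmetric domain. For the excluded manifolds $T^1M_{bip}$ is empty \cite[\S7]{Bla}.

\subsection{Relation with earlier work on rates of mixing}

To our knowledge, no rate of mixing was available for the Bowen--Margulis measure of a compact rank-one manifold with $\Omega$ not strictly convex, even in dimension $3$. The results of \cite{DMS}, and those of Chow--Sarkar \cite{CS} on Anosov subgroups, concern uniformly hyperbolic flows. For non-compact real hyperbolic manifolds with cusps, exponential mixing is due to Li--Pan \cite{LP} in the geometrically finite case; see also Khalil \cite{Khalil}. When $\Omega$ is an ellipsoid, Theorem~\ref{thm:BM} extends this to all strongly positively recurrent hyperbolic manifolds, some of which are geometrically infinite \cite{ST}. Kim--Oh--Pan \cite{KOP} recently adapted the coding of \cite{LP} to certain cusped representations of Fuchsian groups in higher rank, in order to prove local mixing.

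Both of our theorems come from Proposition~\ref{prop:coded}, which concerns measures coded by a countable set of contracting elements of $\Gamma$. Its proof follows the method of Dolgopyat \cite{Dol}, with the Laplace transform argument of \cite{Pol,AGY}. Like Stoyanov \cite{Sto}, we measure the distance between two sequences by the size of the smallest cylinder containing them. We define this size by cross-ratios, so that the non-integrability needed for the method becomes a statement of linear algebra (Lemma~\ref{lem:width}); neither conformality nor irreducibility is used. As in \cite{LP}, a large deviation estimate replaces the doubling property. A similar count of favourable scales appears in Wu's work on contact Anosov flows \cite{Wu}.

To code the Bowen--Margulis measure, we fill a small ball of the limit set with disjoint translates of itself, in the spirit of \cite{Young,ALP,LP}. The translates are chosen greedily, and the exponential tail comes from estimates on Poincar\'e series. No description of the flats or of the ends of $M$ is needed.

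Our rates are not explicit. We also leave open the converse of Theorem~\ref{thm:BM}: does a finite, exponentially mixing Bowen--Margulis measure force a gap at infinity?

\paragraph{Organisation of the paper}
Section~\ref{s:reminders} collects background material. In Section~\ref{s:alphabets} we define the coded measures. Their exponential mixing is proved in Sections~\ref{s:dolgopyat} and~\ref{s:decay}. Theorems~\ref{thm:support} and~\ref{thm:BM} are proved in Sections~\ref{s:support} and~\ref{s:BM}.

\section{Reminders and basic facts}\label{s:reminders}

The letters $C,c$ denote positive constants which may change from line to line, and $X\asymp Y$ means $cY\leq X\leq CY$.

\subsection{The Hilbert metric and the geodesic flow}\label{ss:hilbert}

Let $\Ccal\subset V$ be an open convex cone above $\Omega$, and $\Ccal^*\subset V^*$ the closed cone of linear forms which are non-negative on $\Ccal$. We identify each automorphism of $\Omega$ with its lift of determinant $\pm1$ preserving $\Ccal$. We fix a lift $o\in\Ccal$ of the basepoint, and $o^*$ in the interior of $\Ccal^*$. For $x\in\overline\Ccal$ and $z\in\Ccal$, set $[x/z]=\max\{\beta(x)/\beta(z):\beta\in\Ccal^*\smallsetminus\{0\}\}$. Then
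\[d_\Omega(z,z')=\tfrac12\log\big([z/z']\,[z'/z]\big).\]
We use on $T^1\Omega$ the metric $d(v,w)=\max_{0\leq t\leq1}d_\Omega(\pi\phi_tv,\pi\phi_tw)$, where $\pi$ is the footpoint map, and on $T^1M$ the quotient metric. A point of $\partial\Omega$ is \emph{smooth} if it has a unique supporting hyperplane, and \emph{strongly extremal} if it lies on no non-trivial segment of $\partial\Omega$.

\begin{fact}[{\cite[Lem.\,8.3]{Crampon}, \cite[Lem.\,5.2 \& Prop.\,5.1]{Bla}}]\label{fact:crampon}\
\begin{enumerate}
\item If $c_1,c_2:[0,T]\to\Omega$ parametrise projective segments at constant speeds, then for all $t\in[0,T]$ we have $d_\Omega(c_1(t),c_2(t))\leq d_\Omega(c_1(0),c_2(0))+d_\Omega(c_1(T),c_2(T))$.
\item If $v,w\in T^1\Omega$ point to the same smooth point, then $d(\phi_tv,\phi_{t+t_0}w)\to0$ as $t\to\infty$, for some $t_0\in\R$.
\end{enumerate}
\end{fact}

\subsection{Flags}

Let $W=V\otimes V^*=\End(V)$, with the Euclidean norm induced by one on $V$. The group $\Gamma$ acts on $W$ by $\gamma(x\otimes\alpha)=\gamma x\otimes(\alpha\circ\gamma^{-1})$. It preserves the non-degenerate symmetric bilinear form
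\[\pa{x\otimes\alpha}{y\otimes\beta}=\alpha(y)\beta(x).\]
We write $\|\gamma\|$ for the operator norm of $\gamma$ \emph{on $W$}, and set $\oo=o\otimes o^*$. The norm of a linear map preserving a properly convex cone is comparable to the norm of the image of a fixed interior vector. Hence
\begin{equation}\label{eq:norm}
\|\gamma\|=\|\gamma^{-1}\|\asymp\|\gamma\oo\|\asymp e^{2|\gamma|}.
\end{equation}

We equip $\PR(W)$ with the metric $d_\PR(p,p')=\|p\wedge p'\|/(\|p\|\|p'\|)\leq 1$, and set $\theta(\gamma)=\|\wedge^2\gamma\|/\|\gamma\|^2\in(0,1]$. Say that $p$ is \emph{$c$-expanded} by $\gamma$ if $\|\gamma p\|\geq c\|\gamma\|\|p\|$. By \eqref{eq:norm}, in this case
\begin{equation}\label{eq:expanded}
d_\PR(\gamma p,\gamma\oo)\leq C\theta(\gamma)/c.
\end{equation}

A \emph{flag} is a non-zero element $p=x\otimes\alpha$ with $x\in\overline\Ccal$, $\alpha\in\Ccal^*$ and $\alpha(x)=0$. We set $N(p)=\alpha(o)[x/o]\asymp\|p\|$. A smooth point $\xi=[x]$ carries a unique flag $\hat\xi$ up to scaling. For smooth points $\xi,\eta$, we have $\pa{\hat\xi}{\hat\eta}\neq0$ if and only if their tangent hyperplanes differ, if and only if $[\xi,\eta]$ meets $\Omega$.

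Let $\hat\xi=x\otimes\alpha$, and let $w\in\Ccal$ tend to $x$. The forms which realise the maximum $[z/w]$ converge projectively to $\alpha$. So the Busemann function $b_\xi(z,z')=\lim_{w}(d_\Omega(z,w)-d_\Omega(z',w))$ equals $\frac12\log\frac{\alpha(z)[x/z]}{\alpha(z')[x/z']}$, and in particular
\begin{equation}\label{eq:busemann}
e^{2b_\xi(\gamma^{-1}o,o)}=N(\gamma\hat\xi)/N(\hat\xi).
\end{equation}

\subsection{Non-degenerate groups}\label{ss:nondeg}

Let $g\in\Gamma$ be biproximal, with an axis meeting $\Omega$. Let $x^+,x^-$ be its attracting and repelling fixed points, and $p_\pm$ their flags, scaled so that $\pa{p_-}{p_+}=1$. Then $g$ is biproximal on $W$. In $\PR(\End(W))$, as $n\to\infty$,
\begin{equation}\label{eq:P}
g^n\to P:=\pa{p_-}{\cdot}\,p_+\qquad\text{and}\qquad g^{-n}\to P^\dagger:=\pa{p_+}{\cdot}\,p_-.
\end{equation}
Note that $P^\dagger$ is the adjoint of $P$ for $\pa\cdot\cdot$, just as $\gamma^{-1}$ is the adjoint of $\gamma$.

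\begin{lemma}\label{lem:nondeg}
If $\Gamma$ is strongly irreducible with $T^1M_{bip}\neq\emptyset$, then it is non-degenerate. If $M$ is non-elementary and rank-one, then $\Gamma$ is non-degenerate, and one can take $g$ with $x^\pm$ strongly extremal. Moreover, for any $\Gamma$ and $g$ as in Definition~\ref{def:nondeg}:
\begin{enumerate}
\item there is $k_0\in\Gamma$ such that the four numbers $\pa{p_\pm}{k_0p_\pm}$ are non-zero;
\item each of the orbits $\Gamma x^+$ and $\Gamma x^-$ is dense in $\Lambda_\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the strongly irreducible case $g$ exists by \cite[Cor.\,2.9]{Bla}, and all hyperplanes have infinite orbits. In the rank-one case, let $g$ translate a line with smooth, strongly extremal endpoints; it is biproximal \cite[Fact\,2.6]{Bla}. If $\gamma$ fixes the tangent hyperplane at $x^+$, then it fixes $x^+$. By Fact~\ref{fact:crampon}, $d_\Omega(g^no,\gamma g^no)$ is then bounded for $n\geq0$. By discreteness $\gamma$ commutes with a non-trivial power of $g$, and so preserves its axis. The stabiliser of the axis is virtually cyclic, hence has infinite index. The same applies to $x^-$.

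If all orbits of a group action are infinite, then any finite set has a translate disjoint from itself \cite[Lem.\,2.3]{Neumann}. Applying this to the pair of tangent hyperplanes gives (1). For (2), let $\gamma\in\Gamma$ be proximal. Its repelling hyperplane $H$ does not meet $\Omega$, so any smooth point in $H$ has $H$ as its tangent hyperplane. Hence $\Gamma x^\pm$ contains a point outside $H$, and the iterates of this point converge to the attracting fixed point of $\gamma$.
\end{proof}

\subsection{Patterson--Sullivan and Bowen--Margulis measures}

Let $\Lambda'$ be the set of smooth, strongly extremal points of $\Lambda_\Gamma$. For $r>0$ and $\gamma\in\Gamma$, the \emph{shadow} $O_r(\gamma)$ is the set of $\xi\in\Lambda'$ such that the ray $[o,\xi)$ meets $\overline B(\gamma o,r)$.

\begin{fact}[{\cite[\S1.3 \& Th.\,1.6]{BlaPS}}]\label{fact:PS}
Suppose that $M$ is non-elementary and rank-one, and that $\Gamma$ is divergent. The Patterson--Sullivan measure $\nu$ at $o$ is a probability measure without atoms, concentrated on $\Lambda'$, such that
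\[\nu(\gamma A)=\int_Ae^{-\delta b_\xi(\gamma^{-1}o,o)}\,d\nu(\xi)\qquad\text{for $\gamma\in\Gamma$ and Borel $A\subset\Lambda'$}.\]
Almost every $\xi$ lies, for some $r$, in infinitely many shadows $O_r(\gamma)$, and $\Gamma$ is ergodic for $\nu\otimes\nu$. The Bowen--Margulis measure is a flow-invariant, conservative and ergodic Radon measure on $T^1M$. Its lift to $T^1\Omega$ is equivalent to $\nu\otimes\nu\otimes dt$, in the coordinates given by the two endpoints and the time.
\end{fact}

\section{Alphabets and coded measures}\label{s:alphabets}

From now on $\Gamma$ is non-degenerate, and we keep the notation of Section~\ref{ss:nondeg}. In this section we attach flow-invariant measures to suitable sets of elements of $\Gamma$ which resemble large powers of $g$.

\subsection{Admissible elements}

Let $B^\pm\subset\PR(W)$ be small closed balls centred at $p_\pm$. We represent points $p\in B^+$ and $q\in B^-$ by the vectors such that $\pa{p_-}{p}=\pa{q}{p_+}=1$. We take the balls so small that $\frac12\leq\pa qp\leq2$, and that, for some $R_0$,
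\begin{equation}\label{eq:R0}
[y,x]\text{ meets }\overline B(o,R_0)\quad\text{whenever }x,y\in\overline\Ccal,\ \ x\otimes\alpha\in B^+,\ \ y\otimes\beta\in B^-.
\end{equation}
Call $\gamma\in\Gamma$ \emph{admissible} if its class in $\PR(\End(W))$ belongs to a fixed small neighbourhood of $P$. Since $\gamma$ has determinant $\pm1$ and $P$ has rank one, $\|\gamma\|$ is then large. We choose the neighbourhood so that every admissible $\gamma$ satisfies:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\gamma:B^+\to B^+$ and $\gamma^{-1}:B^-\to B^-$ are well defined and $\frac12$-Lipschitz;
\item\label{A2} $|\gamma|\geq1$, and $e^2\leq\pa{p_-}{\gamma p}\asymp\|\gamma\|$ for $p\in B^+$;
\item\label{A3} $\gamma^{-1}\oo\in B^-$.
\end{enumerate}
Since $PkP=\pa{p_-}{kp_+}P$, it follows from \eqref{eq:P} that
\begin{equation}\label{eq:gkg}
\text{if $k\in\Gamma$ and $\pa{p_-}{kp_+}\neq0$, then $g^nkg^{n'}$ is admissible for all large $n,n'$.}
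\end{equation}

\begin{defi}
An \emph{alphabet} is a set $S$ of admissible elements which contains a positive power $a_0$ of $g$, and an element $a_1$ with $\pa{p_+}{a_1p_+}\neq0$ and $\pa{p_-}{a_1p_-}\neq0$.
\end{defi}

Fix an alphabet $S$. We do not require it to generate a free semi-group, but we use the same letter for a finite word in $S$ (possibly empty) and for its product in $\Gamma$. Setting $\chi(u)=\pa{p_-}{up_+}$, we have
\begin{equation}\label{eq:chi}
\pa q{up}\asymp\chi(u)\quad\text{for }(q,p)\in B^-\times B^+,\qquad\text{and}\qquad\chi(uv)\asymp\chi(u)\chi(v).
\end{equation}

\subsection{The width of a word}

Let $\Lambda^+\subset B^+$ and $\Lambda^-\subset B^-$ be the closures of the sets of points $up_+$ and $u^{-1}p_-$, where $u$ ranges over all words. We define the cross-ratio, and the \emph{width} of a word $u$, by
\[\crr(q,q';p,p')=\frac{\pa qp\pa{q'}{p'}}{\pa q{p'}\pa{q'}p},\qquad\Delta(u)=\sup_{q,q'\in\Lambda^-,\ p,p'\in\Lambda^+}|\log\crr(q,q';up,up')|.\]

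\begin{lemma}\label{lem:width}
There are a finite set of words $\mathcal T$ and constants $C,c,c_0>0$ such that, for every word $u$:
\begin{enumerate}
\item if $v$ is a word of length $n$, then $\Delta(uv)$ and $\Delta(vu)$ are at most $\min(1,C2^{-n})\Delta(u)$;
\item $\Delta(ua)\geq ce^{-8|a|}\Delta(u)>0$ for all $a\in S$;
\item there are $v,v',r,r'\in\mathcal T$ with $|\log\crr(v^{-1}p_-,v'^{-1}p_-;urp_+,ur'p_+)|\geq2c_0\Delta(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspaces $E^\pm\subset W$ spanned by $\Lambda^\pm$ are finite-dimensional, hence invariant under the group generated by $S$. Let $E=E^+/(E^+\cap(E^-)^\perp)$, and let $\bar u$ be the automorphism of $E$ induced by $u$. Projectively, $a_0^{-n}a_1p_+\to p_-$ and $a_0^na_1p_-\to p_+$. So both $E^+$ and $E^-$ contain the plane spanned by $p_+$ and $p_-$, on which the form is non-degenerate. Thus $\dim E\geq2$.

Choose $\mathcal T$ so that the $rp_+$ span $E^+$ and the $v^{-1}p_-$ span $E^-$, for $r,v\in\mathcal T$. Since $E^-$ surjects onto $E^*$, pairs of these vectors give spanning families of $\wedge^2E$ and of its dual. The cross-ratios under consideration lie in $[\frac1{16},16]$, and
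\[\crr(q,q';up,up')-1=\frac{(q\wedge q')(\bar up\wedge\bar up')}{\pa q{up'}\pa{q'}{up}}.\]
By \eqref{eq:chi} and the equivalence of norms, $\Delta(u)$ and the maximum over $\mathcal T$ of the quantity in (3) are both comparable to $\|\wedge^2\bar u\|/\chi(u)^2>0$. This proves (3), and shows that $\Delta(uv)\leq C\Delta(u)\Delta(v)$.

By \ref{A1}, $\Delta(v)\leq C2^{-n}$ if $v$ has length $n$. Together with $v\Lambda^+\subset\Lambda^+$ and $v^{-1}\Lambda^-\subset\Lambda^-$, this gives (1). Finally $\|\wedge^2\bar u\|\leq C\|\wedge^2\overline{ua}\|\,\|a^{-1}\|^2$ and $\chi(ua)\leq C\chi(u)\|a\|$, which gives (2) by \eqref{eq:norm}.
\end{proof}

\subsection{Coded measures}

Let $\Sigma^+=S^\N$ and $\Sigma=S^\Z$, with the shift $\sigma$. We write $[u]\subset\Sigma^+$ for the cylinder of a word $u$. For $x\neq y$ in $\Sigma^+$, let $D(x,y)$ be the width of their longest common prefix. This defines an ultrametric, to which all Lipschitz constants on $\Sigma^+$ refer. If $v$ has length $n$, then $D(vx,vy)\leq C2^{-n}D(x,y)$.

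For $x\in\Sigma^+$, set $p_x=\lim x_0\cdots x_np_+\in B^+$ and $\tau(x)=\frac12\log\pa{p_-}{x_0p_{\sigma x}}$. By \ref{A2}, we have $\tau\geq1$ and $\tau(x)=|x_0|+O(1)$. If $v$ has length $n$, then the Birkhoff sum $\tau_n$ satisfies
\begin{equation}\label{eq:tau}
\tau_n(vx)=\tfrac12\log\pa{v^{-1}p_-}{p_x},\qquad|\tau_n(vx)-\tau_n(vy)|=\tfrac12|\log\crr(v^{-1}p_-,p_-;p_x,p_y)|\leq\tfrac12D(x,y).
\end{equation}

\begin{defi}
A probability measure $\mu$ on $\Sigma^+$ is \emph{regular} if:
\begin{enumerate}
\item there are positive functions $(w_a)_{a\in S}$ on $\Sigma^+$, with $\sum_aw_a=1$ and $\sup_a\Lip(\log w_a)<\infty$, such that the operator $Lf(x)=\sum_aw_a(x)f(ax)$ preserves integrals against $\mu$;
\item $\sum_a\mu[a]e^{\epsilon_0|a|}<\infty$ for some $\epsilon_0>0$.
\end{enumerate}
\end{defi}

Such a measure is $\sigma$-invariant, and we also write $\mu$ for its invariant extension to $\Sigma$. We have $L^nf(x)=\sum_vw_v(x)f(vx)$, the sum being over words of length $n$, with $w_v$ a product of $n$ weights. By Lemma~\ref{lem:width}, uniformly in the words,
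\begin{equation}\label{eq:gibbs}
\Lip(\log w_v)\leq C,\qquad w_v\asymp\mu[v],\qquad\mu[uv]\asymp\mu[u]\mu[v].
\end{equation}

For $\omega\in\Sigma$, define $p_\omega$ and $\tau(\omega)$ using the non-negative coordinates, and let $q_\omega=\lim\omega_{-1}^{-1}\cdots\omega_{-n}^{-1}p_-\in B^-$. Both $p_\omega=x\otimes\alpha$ and $q_\omega=y\otimes\beta$ are flags. By \eqref{eq:R0},
\[t\longmapsto[y+e^{2t}\alpha(y)x]\]
is a unit-speed geodesic of $\Omega$; let $\Pi(\omega,t)\in T^1\Omega$ be its tangent vector at time $t$. Since $\omega_0p_{\sigma\omega}=e^{2\tau(\omega)}p_\omega$, and $\omega_0q_{\sigma\omega}$ is proportional to $q_\omega$,
\begin{equation}\label{eq:equiv}
\omega_0\Pi(\sigma\omega,t)=\Pi(\omega,t+\tau(\omega)).
\end{equation}
Thus $\Pi$ induces a continuous map from the suspension of $(\Sigma,\sigma)$ under $\tau$ to $T^1M$, which intertwines the flows. The \emph{coded measure} $m_\mu$ is the image of the normalised restriction of $\mu\otimes dt$ to $\{0\leq t<\tau(\omega)\}$.

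\begin{lemma}\label{lem:holder}
If $\omega,\omega'$ agree on $[-k,k]$, with $k\geq0$, then $|\tau(\omega)-\tau(\omega')|\leq C2^{-k}$, and $d(\Pi(\omega,t),\Pi(\omega',t))\leq C2^{-k}$ for $-1\leq t\leq\tau(\omega)+2$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:tau}. For bounded $t$, the footpoint of $\Pi(\omega,t)$ stays in a compact subset of $\Omega$ and is a Lipschitz function of $(q_\omega,p_\omega,t)$. By \ref{A1}, the two geodesics are therefore $C2^{-k}$-close at time $-1$. By \eqref{eq:equiv} and the same argument for $\sigma\omega$ and $\sigma\omega'$, they are $C2^{-k}$-close at time $\tau(\omega)+3$. Now apply Fact~\ref{fact:crampon}.1.
\end{proof}

The next two sections are devoted to the following statement.

\begin{prop}\label{prop:coded}
For every alphabet $S$ and every regular measure $\mu$ on $S^\N$, the coded measure $m_\mu$ is exponentially mixing.
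\end{prop}

\section{Twisted transfer operators}\label{s:dolgopyat}

Let $L_zf=L(e^{-z\tau}f)$. For $|\mathrm{Re}\,z|<\epsilon_0$, this is a holomorphic family of bounded operators on the Banach space of complex Lipschitz functions on $\Sigma^+$. We shall establish the following.

\begin{prop}\label{prop:resolvent}
The measure $\mu$ is ergodic. There is $\epsilon>0$ such that $(1-L_z)^{-1}$ is meromorphic on the strip $|\mathrm{Re}\,z|<\epsilon$, with only one pole, which is simple and located at $0$. In this strip its norm is $O(|\mathrm{Im}\,z|^2)$ as $|\mathrm{Im}\,z|\to\infty$.
\end{prop}

Fix $b_0>0$, and let $b\in\R$ with $|b|\geq b_0$. Constants may depend on $b_0$, but not on $b$. We set $\Lip_b(f)=\Lip(f)/|b|$ and $\|f\|_b=\|f\|_\infty+\Lip_b(f)$.

The \emph{cell} of $x\in\Sigma^+$ is the cylinder of the shortest prefix $u$ of $x$ such that $|b|\Delta(u)\leq1$. The cells form a partition of $\Sigma^+$, their words have length at most $C\log(2+|b|)$, and points in distinct cells are at distance more than $1/|b|$. Given $T>0$, a cell $[u]$ is \emph{good} if $u$ is empty or its last letter $a$ satisfies $|a|\leq T$; otherwise it is \emph{bad}. By Lemma~\ref{lem:width}.2, there is $c_T>0$ such that $|b|\Delta(u)\geq c_T$ for all good cells.

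\subsection{Cancellation in good cells}

Given $A\geq1$, a pair of functions $(f,H)$ is \emph{controlled} if
\[H>0,\qquad|f|^2\leq H,\qquad\Lip_b(\log H)\leq A,\qquad\Lip_b(f/\sqrt H)\leq A.\]

\begin{lemma}\label{lem:cancel}
There are $A\geq16$ and $n\geq1$ with the following properties.
\begin{enumerate}
\item If $\Lip_b(\log H)\leq A$, then $\Lip_b(\log L^nH)\leq A/4$.
\item For every $T$ there is $\eta\in(0,1)$, independent of $b$, such that to any controlled pair $(f,H)$ one can associate $\psi:\Sigma^+\to[\frac12,1]$ for which $(L_{ib}^nf,\psi L^nH)$ is controlled, $\Lip_b(\log\psi)\leq1$, and $\int_{[u]}(1-\psi)\,d\mu\geq\eta\mu[u]$ for each good cell $[u]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_1$ bound all $\Lip_b(\log w_v)$, and set $A=16(C_1+1)$. Take $n$ larger than the lengths of the words of $\mathcal T$, and so large that words $v$ of length $n$ satisfy $D(vx,vy)\leq\lambda D(x,y)$, where $\lambda A\leq\min(1,c_0/4\pi)$. Then $\Lip_b(\log L^nH)\leq C_1+1$, which proves (1).

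Let $\varphi=f/\sqrt H$ and $\varphi'=L^n_{ib}f/\sqrt{L^nH}$. Then
\[\varphi'(x)=\sum_vc_v(x)e^{-ib\tau_n(vx)}\varphi(vx),\qquad c_v(x)=w_v(x)\sqrt{H(vx)/L^nH(x)}.\]
We have $\sum_vc_v\leq1$ by the Cauchy--Schwarz inequality, and $\Lip_b(\log c_v)\leq2C_1+1$. So $\sum_v|c_v(x)-c_v(y)|\leq2(2C_1+1)|b|D(x,y)$. With \eqref{eq:tau}, we get $|\varphi'|\leq1$ and $\Lip_b(\varphi')\leq A/4$.

Let $[u]$ be a good cell, and take $v,v',r,r'$ from Lemma~\ref{lem:width}.3. Adding letters $a_0$ on the left of $v$ and $v'$ does not change the points $v^{-1}p_-$ and $v'^{-1}p_-$, so we may assume that both words have length $n$. Set $x=ura_0a_0\cdots$ and $x'=ur'a_0a_0\cdots$. By \eqref{eq:tau},
\[\Theta:=\tau_n(vx)-\tau_n(v'x)-\tau_n(vx')+\tau_n(v'x')\quad\text{satisfies}\quad c_0\Delta(u)\leq|\Theta|\leq\tfrac12\Delta(u).\]

We claim that $|\varphi'|^2\leq1-s$ at $x$ or at $x'$, for some $s=s(T)>0$. Suppose not. For a word $\mathsf v$ of length $n$, set $Z_{\mathsf v}(y)=e^{-ib\tau_n(\mathsf vy)}f(\mathsf vy)/\sqrt{L^nH(y)}$. Since $\varphi'=\sum w_{\mathsf v}Z_{\mathsf v}$,
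\[\sum_{\mathsf v}w_{\mathsf v}(y)\,|Z_{\mathsf v}(y)-\varphi'(y)|^2+\sum_{\mathsf v}w_{\mathsf v}(y)\Big(\frac{H(\mathsf vy)}{L^nH(y)}-|Z_{\mathsf v}(y)|^2\Big)=1-|\varphi'(y)|^2.\]
All terms are non-negative, and $w_v,w_{v'}$ are bounded below because $v,v'$ range over a finite set. For small $s$, for $\mathsf v\in\{v,v'\}$ and $y\in\{x,x'\}$, we deduce that $|Z_{\mathsf v}(y)-\varphi'(y)|\leq C\sqrt s$ and $|\varphi(\mathsf vy)|\geq\frac12$. Hence the argument of $Z_v(x)\overline{Z_{v'}(x)}\,\overline{Z_v(x')}Z_{v'}(x')$ is $O(\sqrt s)$. Modulo $2\pi$, this argument equals
\[-b\Theta+\arg\frac{\varphi(vx)}{\varphi(vx')}-\arg\frac{\varphi(v'x)}{\varphi(v'x')}.\]
Each of the last two terms has absolute value at most $\pi\lambda A|b|\Delta(u)\leq c_0|b|\Delta(u)/4$. So the absolute value of the sum lies between $c_0c_T/2$ and $1$. This is a contradiction for small $s$, and the claim follows.

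Since $\Lip_b(\varphi')\leq A/4$, Lemma~\ref{lem:width}.1 gives $|\varphi'|^2\leq1-s/2$ on a cylinder $[ur'']$ containing $x$ or $x'$, where the length of $r''$ depends only on $T$. The word $r''$ ranges over a finite set. Therefore $\mu[ur'']\geq c\mu[u]$ and $|b|\Delta(ur'')\geq c$, with $c$ depending on $T$. Choose one such cylinder in each good cell, and let $\psi$ equal $1-s'$ on these cylinders and $1$ elsewhere. Points where $\psi$ takes different values are at distance at least $c/|b|$. So $\Lip_b(\log\psi)\leq1$ if $s'\leq s/2$ is small enough, and then $\psi$ has all the required properties.
\end{proof}

\subsection{Most cells are good}

\begin{lemma}\label{lem:LD}
One can choose $T$ and $c>0$ such that, for all integers $k\geq\log(2+|b|)$, the set of $x$ for which at least half of the points $\sigma^nx,\sigma^{2n}x,\dots,\sigma^{kn}x$ lie in bad cells has measure at most $e^{-ck}$.
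\end{lemma}

\begin{proof}
Suppose that $j<j'$, and that the cells of $\sigma^{nj}x$ and $\sigma^{nj'}x$ end at the same position $l$ of $x$. By Lemma~\ref{lem:width},
\[1<|b|\Delta(x_{nj}\cdots x_{l-1})\leq C2^{-n(j'-j)}|b|\Delta(x_{nj'}\cdots x_{l-1})\leq C2^{-n(j'-j)}e^{8|x_l|}.\]
So at most $C|x_l|$ of the $k$ cells end at position $l$. All of them end before position $C'k$, for some integer $C'$. Hence the number of bad ones is at most $C\sum_{l<C'k}X(x_l)$, where $X(a)=|a|\mathbf 1_{|a|>T}$ and $C,C'$ do not depend on $T$. Applying $L$ repeatedly,
\[\int\exp\Big(\epsilon_0\sum_{l<C'k}X(x_l)\Big)d\mu\leq\Big(\sup_y\sum_aw_a(y)e^{\epsilon_0X(a)}\Big)^{C'k}.\]
The supremum tends to $1$ as $T\to\infty$, so Markov's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem:imaginary}
We have $\|L_{ib}^\ell\|_b\leq C(2+|b|)e^{-c\ell}$ for all $\ell\geq0$ and $|b|\geq b_0$.
\end{lemma}

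\begin{proof}
Let $\|f\|_b\leq1$, so that $(f,1)$ is controlled. Iterating Lemma~\ref{lem:cancel}, we obtain functions $\psi_j$ such that $|L_{ib}^{nk}f|^2\leq H_k$, where $H_0=1$ and $H_j=\psi_jL^nH_{j-1}$.

Let $\varpi$ equal $1+\eta e^{-A}$ on good cells and $1$ on bad cells; then $\Lip_b(\log\varpi)\leq1$. Set $K_0=1$ and $K_j=\varpi\psi_jL^nK_{j-1}$. By induction and Lemma~\ref{lem:cancel}.1, $\Lip_b(\log K_j)\leq A$, and $L^nK_{j-1}$ varies by a factor at most $e^A$ on each cell. On a good cell, it follows that $\int_{[u]}\psi_jL^nK_{j-1}\,d\mu\leq(1-\eta e^{-A})\int_{[u]}L^nK_{j-1}\,d\mu$. Hence $\int K_j\,d\mu\leq\int K_{j-1}\,d\mu$, and
\[\int\prod_{j=1}^k(\varpi\psi_j)\circ\sigma^{nj}\,d\mu=\int K_k\,d\mu\leq1.\]
By Lemma~\ref{lem:LD}, for $k\geq\log(2+|b|)$,
\begin{equation}\label{eq:L2}
\|L_{ib}^{nk}f\|_{L^2(\mu)}^2\leq\int H_k\,d\mu=\int\prod_{j=1}^k\psi_j\circ\sigma^{nj}\,d\mu\leq(1+\eta e^{-A})^{-k/2}+e^{-ck}.
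\end{equation}

On the other hand, \eqref{eq:tau} and \eqref{eq:gibbs} give, for every Lipschitz $F$,
\[\|L_{ib}^\ell F\|_b\leq C\|F\|_\infty+C2^{-\ell}\|F\|_b,\qquad\|L_{ib}^\ell F\|_\infty\leq C\|F\|_{L^1(\mu)}+C2^{-\ell}|b|\,\|F\|_b;\]
for the second inequality, compare $|F(vx)|$ with the mean of $|F|$ on $[v]$. In particular the norms $\|L_{ib}^\ell\|_b$ are uniformly bounded. Using both inequalities with $\ell=nk$, and then \eqref{eq:L2}, we get $\|L_{ib}^{3nk}\|_b\leq C(2+|b|)e^{-ck}$ for $k\geq\log(2+|b|)$. The uniform bound extends this to all exponents, after decreasing $c$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:resolvent}}

By \eqref{eq:gibbs}, for real $f$ and with constants independent of $\ell$,
\[\osc(L^\ell f)\leq(1-c)\osc(f)+C2^{-\ell}\Lip(f),\qquad\Lip(L^\ell f)\leq C\osc(f)+C2^{-\ell}\Lip(f),\]
where $\osc=\sup-\inf$. So $L^\ell$ strictly contracts the seminorm $\osc+s\Lip$, for $s$ small and $\ell$ large. Thus $1$ is a simple eigenvalue of $L$, and the rest of the spectrum lies in a smaller disc. In particular $\mu$ is mixing, hence ergodic. By analytic perturbation theory, for $z$ near $0$ the operator $L_z$ has a simple eigenvalue $1-z\int\tau\,d\mu+O(z^2)$, and the rest of its spectrum stays away from $1$. This proves the statement on a square $\{|\mathrm{Re}\,z|,|\mathrm{Im}\,z|\leq2b_0\}$, for some $0<b_0<\epsilon_0/2$.

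Let now $|b|\geq2b_0$. On the disc $|z-ib|\leq b_0$, the function $\log\|L_z^\ell\|_b$ is subharmonic and at most $C\ell$. On the vertical diameter it is at most $\log(C(2+|b|))-c\ell$, by Lemma~\ref{lem:imaginary}. In each half-disc, the harmonic measure of the circular arc, seen from $a+ib$, tends to $0$ with $a$, independently of $b$. So there is $\epsilon>0$ such that
\[\|L_{a+ib}^\ell\|_b\leq C(2+|b|)e^{-c\ell/2}\qquad\text{for }|a|<\epsilon.\]
We conclude by summing over $\ell$. Passing from $\|\cdot\|_b$ to the Lipschitz norm costs a factor $O(|b|)$.\qed

\section{Proof of Proposition~\ref{prop:coded}}\label{s:decay}

\subsection{The Laplace transform of the correlation function}

Let $\|f_1\|_{\Lip},\|f_2\|_{\Lip}\leq1$ and $0<h\leq1$. Set $G=f_2\circ\Pi$. Let $F$ be the convolution in $t$ of $f_1\circ\Pi$ with a fixed smooth probability density, rescaled to be supported in $[-h,h]$. Then $|F-f_1\circ\Pi|\leq h$, and $F,G$ are functions on the suspension.

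Take a smooth non-decreasing function $\zeta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\beta(\omega,s)=\zeta(s)-\zeta(s-\tau(\omega))$. It is supported in $\{0\leq s\leq\tau(\omega)+1\}$, and $\sum_{n\in\Z}\beta(\sigma^n\omega,s-\tau_n(\omega))=1$. So, up to the factor $\int\tau\,d\mu$, the correlation of $F$ and $G$ at time $t$ is $\iint(\beta F)(\omega,s)G(\omega,s+t)\,ds\,d\mu$. Inserting the partition of unity again, we see that for $t>1$ this equals
\[\varrho(t):=\sum_{n\geq0}\iint(\beta F)(\omega,s)\,(\beta G)(\sigma^n\omega,s+t-\tau_n(\omega))\,ds\,d\mu(\omega),\]
because the terms with $n<0$ vanish. We use this formula to define $\varrho$ on all of $\R$. For small $\mathrm{Re}\,z>0$ we have, with absolute convergence,
\[\hat\varrho(z):=\int_\R e^{-zt}\varrho(t)\,dt=\sum_{n\geq0}\int F_z\cdot(G_z\circ\sigma^n)\,e^{-z\tau_n}\,d\mu,\]
where $F_z(\omega)=\int e^{zs}(\beta F)(\omega,s)\,ds$ and $G_z(\omega)=\int e^{-zs}(\beta G)(\omega,s)\,ds$.

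\subsection{Meromorphic continuation}

Let $t_a=\sup_{[a]}\tau$. Fix $\epsilon_1\in(0,\epsilon)$ so small that
\begin{equation}\label{eq:moment}
\sup_x\sum_aw_a(x)e^{5\epsilon_1t_a}\leq\tfrac32,
\end{equation}
and let $|\mathrm{Re}\,z|\leq\epsilon_1$. Let $\omega^{(k)}$ agree with $\omega$ on $[-k,k]$ and have all its other letters equal to $a_0$. Set $F_{z,0}(\omega)=F_z(\omega^{(0)})$ and $F_{z,k}(\omega)=F_z(\omega^{(k)})-F_z(\omega^{(k-1)})$ for $k\geq1$, and define $G_{z,l}$ likewise. Thus $F_z=\sum_kF_{z,k}$, and $F_{z,k}$ is holomorphic in $z$ and depends only on the word $\omega_{-k}\cdots\omega_k$. Lemma~\ref{lem:holder} and five integrations by parts in $s$ give
\[|F_{z,k}(\omega)|\leq J_z2^{-k}e^{2\epsilon_1t_{\omega_0}},\qquad|G_{z,l}(\omega)|\leq C2^{-l}e^{2\epsilon_1t_{\omega_0}},\qquad\text{where }J_z=Ch^{-5}(1+|z|)^{-5}.\]

Consider $I_{k,l,n}=\int F_{z,k}\cdot(G_{z,l}\circ\sigma^n)e^{-z\tau_n}\,d\mu$. By \eqref{eq:moment},
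\[\sum_{n\leq k+l}|I_{k,l,n}|\leq CJ_z(3/4)^{k+l}.\]
For $n>k+l$, the invariance of $\mu$ and the definition of $L$ give $I_{k,l,n}=\int\Psi_l\cdot L_z^{n-k-l-1}\Phi_k\,d\mu$, where
\[\Phi_k(x)=\sum_{v\in S^{2k+1}}w_v(x)\,e^{-z\tau_{k+1}(\sigma^k(vx))}F_{z,k}(v),\qquad\Psi_l(x)=e^{-z\tau_l(x)}G_{z,l}(x_0\cdots x_{2l}).\]
By \eqref{eq:tau}, \eqref{eq:gibbs} and \eqref{eq:moment}, we have $\|\Phi_k\|_{\Lip}\leq C(1+|z|)J_z(3/4)^k$ and $\|\Psi_l\|_{L^1(\mu)}\leq C(3/4)^l$. For $\mathrm{Re}\,z>0$ we obtain
\[\hat\varrho(z)=\sum_{k,l\geq0}\Big(\sum_{n\leq k+l}I_{k,l,n}+\int\Psi_l\cdot(1-L_z)^{-1}\Phi_k\,d\mu\Big).\]

By Proposition~\ref{prop:resolvent}, the right-hand side is meromorphic for $|\mathrm{Re}\,z|<\epsilon_1$, with at most a simple pole at $0$. Away from $0$ it is $O(h^{-5}(1+|z|)^{-2})$. We invert the Laplace transform, and move the line of integration to $\mathrm{Re}\,z=-\epsilon_1/2$. This gives, for $t>1$,
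\[\varrho(t)=\operatorname{Res}_0\hat\varrho+O(h^{-5}e^{-\epsilon_1t/2}).\]
The suspension flow is ergodic since $\mu$ is. By the mean ergodic theorem, the limit of the correlation of $F$ and $G$ must therefore be the product of their means. Replacing $F$ by $f_1\circ\Pi$ creates an error $O(h)$. Taking $h=e^{-\epsilon_1t/12}$ completes the proof.\qed

\section{Proof of Theorem~\ref{thm:support}}\label{s:support}

Let $S$ be the set of all admissible elements. It is an alphabet: by \eqref{eq:gkg} and Lemma~\ref{lem:nondeg}.1, we can take $a_1=g^nk_0g^n$ with $n$ large. Choose positive constants $w_a$ with $\sum_aw_a=1$ and $\sum_aw_ae^{|a|}<\infty$. The associated Bernoulli measure $\mu$ is regular, so $m_\mu$ is exponentially mixing by Proposition~\ref{prop:coded}.

Since $\mu$ has full support, the support of $m_\mu$ is the closure of the projection of $\Pi(\Sigma\times\R)$ to $T^1M$. It is contained in $T^1M_{bip}$, because the endpoints of coded geodesics are limits of points of $\Gamma x^\pm$.

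Conversely, by Lemma~\ref{lem:nondeg}.2, the geodesics of $\Omega$ which go from a point of $\Gamma x^-$ to a point of $\Gamma x^+$ project to a dense subset of $T^1M_{bip}$. Up to the action of $\Gamma$, such a geodesic goes from $kx^-$ to $x^+$, for some $k\in\Gamma$. Then $\pa{p_-}{k^{-1}p_+}=\pa{kp_-}{p_+}\neq0$, so $a=g^nk^{-1}g^n$ belongs to $S$ for large $n$. Consider the sequence with $\omega_{-1}=a$ and all other letters equal to $a_0$. It codes the geodesic from $a^{-1}x^-=g^{-n}kx^-$ to $x^+$, which is the image of the given one under $g^{-n}$. Hence the support of $m_\mu$ is $T^1M_{bip}$. The last sentence of the theorem follows from Lemma~\ref{lem:nondeg}.\qed

\section{The Bowen--Margulis measure}\label{s:BM}

In this section we prove Theorem~\ref{thm:BM}, by showing that the Bowen--Margulis measure is a coded measure. We assume that $M$ is non-elementary and rank-one, that $x^\pm$ are strongly extremal, and that $o,R,\kappa$ are as in Definition~\ref{def:gap}. We are free to decrease $\kappa$.

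\subsection{Cutting segments}

Let $\gamma\in\Gamma$ and $0\leq T\leq|\gamma|$. Along $[o,\gamma o]$, consider the last point of $\Gamma\cdot\overline B(o,R)$ at distance at most $T$ from $o$, and the first one at distance at least $T$. They lie in balls $\overline B(\gamma_1o,R)$ and $\overline B(\gamma_1\gamma_2o,R)$. We obtain a decomposition $\gamma=\gamma_1\gamma_2\gamma_3$, which we call a \emph{cut at time $T$}, such that
\begin{equation}\label{eq:cut}
\begin{gathered}
\gamma_2\in\Gamma_R,\qquad|\gamma_1|\leq T+R,\qquad|\gamma_1|+|\gamma_2|\geq T-R,\\
|\gamma_3|\leq|\gamma|-T+R,\qquad|\gamma_1|+|\gamma_2|+|\gamma_3|\leq|\gamma|+4R.
\end{gathered}
\end{equation}
The gap at infinity will be used through the estimate
\begin{equation}\label{eq:gap}
\sum_{\gamma_2\in\Gamma_R,\ |\gamma_2|\geq t}e^{-\delta|\gamma_2|}\leq Ce^{-\kappa t}\qquad(t\in\R).
\end{equation}

\begin{lemma}\label{lem:growth}
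Let $\vartheta$ be either the function $\theta$ or the constant $1$. If $Z_n=\sum_{n\leq|\gamma|<n+1}e^{-\delta|\gamma|}\vartheta(\gamma)$ tends to $0$, then $\sum_\gamma e^{-s|\gamma|}\vartheta(\gamma)<\infty$ for some $s<\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:norm} and \eqref{eq:cut}, any cut satisfies $\|\gamma\|\asymp\|\gamma_1\|\|\gamma_2\|\|\gamma_3\|$, hence $\vartheta(\gamma)\leq C\vartheta(\gamma_1)\vartheta(\gamma_3)$. For $s\in[\delta-\kappa,\delta]$, let $Q(X)=\sum_{|\gamma|\leq X}e^{-s|\gamma|}\vartheta(\gamma)$. Cutting at a time $T\geq R$ all elements with $|\gamma|>T$, we get
\[Q(X)\leq Q(T)+C\,\Theta_T(s)\,Q(X),\qquad\Theta_T(s)=\sum e^{-s(|\gamma_1|+|\gamma_2|)}\vartheta(\gamma_1).\]
Here the sum is over the pairs satisfying the first line of \eqref{eq:cut}, and $C$ does not depend on $T,s,X$. By \eqref{eq:gap}, $\Theta_T(\delta)\leq C\sum_{n\leq T+R}Z_ne^{-\kappa(T-n)}$, which tends to $0$ as $T\to\infty$. For fixed $T$, the function $\Theta_T$ is continuous on $[\delta-\kappa,\delta]$. So we can choose $T$, and then $s<\delta$, with $C\Theta_T(s)\leq\frac12$. Then $Q(X)\leq2Q(T)$ for all $X$.
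\end{proof}

If $\Gamma$ were not divergent, Lemma~\ref{lem:growth} with $\vartheta=1$ would contradict the definition of $\delta$. So \emph{$\Gamma$ is divergent}, and Fact~\ref{fact:PS} applies.

\subsection{Shadows}

We view $\Lambda'$ inside $\PR(W)$ through $\xi\mapsto\hat\xi$. All points of $\Lambda'\smallsetminus\{x^-\}$ converge to $p_+$ under iteration of $g$, so every neighbourhood of $p_+$ has positive $\nu$-measure. We record five properties of shadows.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $\xi\in O_r(\gamma)$, then $b_\xi(o,\gamma o)\geq|\gamma|-2r$. By \eqref{eq:busemann}, $\gamma^{-1}\hat\xi$ is $c_r$-expanded by $\gamma$, for some $c_r>0$.
\item\label{S2} By Fact~\ref{fact:PS}, $\nu(O_r(\gamma))\leq C_re^{-\delta|\gamma|}$, and $\nu(\gamma A)\geq e^{-\delta|\gamma|}\nu(A)$ for all Borel sets $A$.
\item\label{S3} If $O_r(\gamma)$ meets $O_r(\gamma')$, then $|\gamma^{-1}\gamma'|\leq\big||\gamma'|-|\gamma|\big|+4r$.
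\item\label{S4} If $\gamma^{-1}\oo\in B^-$, then $\gamma(\Lambda'\cap B^+)\subset O_{R_0}(\gamma)$, by \eqref{eq:R0}.
\item\label{S5} There is $R'$ such that almost every $\xi$ lies in infinitely many shadows $O_{R'}(\gamma)$.
\end{enumerate}
For \ref{S5}, consider the lower limit of the distance to $\Gamma o$ along $[o,\xi)$. It is almost everywhere finite, and it is $\Gamma$-invariant by Fact~\ref{fact:crampon}.2. Hence it is almost everywhere constant.

The next lemma is a variant of results of Abels--Margulis--Soifer \cite{AMS} and of Yang's extension lemma \cite{Yang}.

\begin{lemma}\label{lem:extension}
There are a finite set $\mathcal F\subset\Gamma$ and $c,\rho_0>0$ such that, for each $\gamma\in\Gamma$, some $f\in\mathcal F$ satisfies:
\begin{enumerate}
\item all points of $fB^+$ are $c$-expanded by $\gamma$;
\item $(\gamma f)^{-1}\oo\in B^-$;
\item if $d_\PR(\gamma fp_+,p_+)<\rho_0$, then $\gamma f$ is admissible.
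\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k_1,k_2,k_3\in\Gamma$ such that the points $k_ix^+$ are distinct, and write $k_ip_+=x_i\otimes\alpha_i$. By strong extremality, for $i\neq j$, the sums $x_i+x_j$ and $\alpha_i+\alpha_j$ are interior to $\Ccal$ and $\Ccal^*$. So, for small $c$, the inequality $\|\gamma x_i\|\geq c\|\gamma o\|$ fails for at most one $i$, and so does $\|\alpha_i\circ\gamma^{-1}\|\geq c\|o^*\circ\gamma^{-1}\|$. Hence for some $i$ the flag $k_ip_+$ is $c'$-expanded by $\gamma$, with $c'$ independent of $\gamma$.

Take $f=k_ig^n$, and let $n\to\infty$. The set $fB^+$ shrinks to $k_ip_+$, which gives (1). By \eqref{eq:P}, the distance in $\PR(\End(W))$ from $\gamma f$ to $\pa{p_-}\cdot p'$ tends to $0$ uniformly in $\gamma$, where $p'$ is the unit flag proportional to $\gamma k_ip_+$, and so to $\gamma fp_+$. This gives (3). The adjoint operator sends $\oo$ to $\pa{p'}\oo p_-$, and $\pa{p'}\oo$ is bounded below on unit flags; this gives (2). It remains to fix $n$ large.
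\end{proof}

\begin{lemma}\label{lem:theta}
After decreasing $\kappa$, we have $\sum_{\gamma\in\Gamma}e^{-(\delta-\kappa)|\gamma|}\theta(\gamma)<\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extension}.2 and \ref{S4}, there is $r$ such that each $O_r(\gamma)$ contains a set $\gamma f(\Lambda'\cap B^+)$ with $f\in\mathcal F$. So $\nu(O_r(\gamma))\geq ce^{-\delta|\gamma|}$ by \ref{S2}. With $\vartheta=\theta$, we get
\[Z_n\leq C\int\sum_{n\leq|\gamma|<n+1}\theta(\gamma)\mathbf 1_{O_r(\gamma)}\,d\nu.\]
By \ref{S3}, the number of non-zero terms at any point is bounded. By dominated convergence and Lemma~\ref{lem:growth}, it is enough to show that $\theta(\gamma_n)\to0$ whenever $|\gamma_n|\to\infty$ and all $O_r(\gamma_n)$ contain a given $\xi\in\Lambda'$.

Since $\xi$ is extremal, $\gamma_no\to\xi$. After extracting and normalising, $\gamma_n$ and $\gamma_n^{-1}$ converge to non-zero $T,T'\in\End(V)$, which preserve $\overline\Ccal$ and satisfy $T'T=0$. The vector $To$ spans $\xi$, and $To\pm Tz\in\overline\Ccal$ for all small $z\in V$. By extremality the image of $T$ is $\xi$. For $\beta\in\Ccal^*$, the form $\beta\circ T'\in\Ccal^*$ then vanishes at the smooth point $\xi$, so $T'$ has rank one too. Thus the action of $\gamma_n$ on $W$ converges projectively to a rank-one operator, and $\theta(\gamma_n)\to0$.
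\end{proof}

\subsection{An alphabet with an exponential tail}

\begin{prop}\label{prop:tail}
There are an open ball centred at $p_+$ and contained in $B^+$, with trace $U$ on $\Lambda'$, and an alphabet $S$, such that the sets $aU$, for $a\in S$, are disjoint subsets of $U$ whose union has full measure in $U$. Moreover $\sum_{a\in S}e^{\epsilon|a|}\nu(aU)<\infty$ for some $\epsilon>0$.
\end{prop}

\begin{proof}
\emph{Choice of $U$.} For $\rho>0$ and $K\geq1$, let
\[E_K=\{\gamma\in\Gamma:|d_\PR(\gamma\oo,p_+)-\rho|\leq K\theta(\gamma)\}.\]
Any finite subset of $\Gamma$ lies in $E_K$ for large $K$. The integral over $\rho$ of $\sum_{E_K}e^{-(\delta-\kappa)|\gamma|}$ is finite by Lemma~\ref{lem:theta}. So we can fix $\rho$, smaller than $\rho_0$ and than the radius of $B^+$, such that
\begin{equation}\label{eq:EK}
\sum_{\gamma\in E_K}e^{-(\delta-\kappa)|\gamma|}<\infty\qquad\text{for all }K.
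\end{equation}
Let $U=\{\xi\in\Lambda':d_\PR(\hat\xi,p_+)<\rho\}$.

\emph{Choice of $S$.} For large $n$, the element $a_1=g^nk_0g^n$ is admissible, $a_1U\subset U$, and $p_+\notin a_1B^+$. Next take an admissible power $a_0$ of $g$ with $a_0U\subset U\smallsetminus a_1U$. Starting from $\{a_0,a_1\}$, go through the admissible elements $a$ such that $aU\subset U$, in order of non-decreasing $|a|$. Keep $a$ if $aU$ is disjoint from the translates of $U$ kept so far. This produces an alphabet $S$ such that
\begin{equation}\label{eq:greedy}
\text{if $a'$ is admissible and $a'U\subset U$, then $a'U$ meets $aU$ for some $a\in S$ with $|a|\leq|a'|+C$.}
\end{equation}
Set $r=R+R'$, and
\[Y_t=U\smallsetminus\bigcup_{a\in S,\ |a|\leq t}aU,\qquad\mathcal G=\{\gamma\in\Gamma:O_r(\gamma)\cap Y_{|\gamma|-R}\neq\emptyset\}.\]

\emph{Claim: for $K$ large, each $\gamma\in\mathcal G\smallsetminus E_K$ can be written $a\gamma'$, with $a\in S$, $\gamma'\in E_K$ and $|a|+|\gamma'|\leq|\gamma|+C$.}

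Take $\xi\in O_r(\gamma)\cap Y_{|\gamma|-R}$, and $f$ as in Lemma~\ref{lem:extension}. By \ref{S1} and \eqref{eq:expanded}, the point $\xi$ and all points of $\gamma fU$ lie within $C\theta(\gamma)$ of $\gamma\oo$. Since $\gamma\notin E_K$, for $K$ large they all lie on the same side of the sphere of radius $\rho$ about $p_+$. As $\xi\in U$, we get $\gamma fU\subset U$. In particular $\gamma fp_+\in U$, so $\gamma f$ is admissible.

By \eqref{eq:greedy}, there are $a\in S$ with $|a|\leq|\gamma|+C$ and a point $\xi'\in aU\cap\gamma fU$. By \ref{A3}, \ref{S4} and \ref{S3}, the element $\gamma'=a^{-1}\gamma$ satisfies $|a|+|\gamma'|\leq|\gamma|+C$, with $C$ independent of $K$.

If $|a|>|\gamma|-R$, then $\gamma'$ belongs to a fixed finite set, hence to $E_K$. Otherwise $\xi\notin aU$, so $a^{-1}\xi\notin U$, whereas $a^{-1}\xi'\in U$. Both of these points have the form $\gamma'p$, where $p$ is $c$-expanded by $\gamma$. By \eqref{eq:norm},
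\[\|\gamma'p\|\geq\|\gamma p\|/\|a\|\geq c\|\gamma\|\|p\|/\|a\|\geq c'\|\gamma'\|\|p\|.\]
By \eqref{eq:expanded}, both points lie within $C\theta(\gamma')$ of $\gamma'\oo$. One is inside the ball and the other is not, so $\gamma'\in E_K$ for $K$ large. This proves the claim.

\emph{The tail.} Let $t\geq0$. By \ref{S5}, almost every $\xi\in Y_t$ lies in a shadow $O_{R'}(\gamma)$ with $|\gamma|>t$. Cut $\gamma$ at time $t$. By Fact~\ref{fact:crampon}.1, $[o,\gamma o]$ stays within $R'$ of $[o,\xi)$, so $\xi\in O_r(\gamma_1)\cap O_r(\gamma_1\gamma_2)$. Since $|\gamma_1|-R\leq t$, we have $\gamma_1\in\mathcal G$. Moreover $|\gamma_1\gamma_2|\geq|\gamma_1|+|\gamma_2|-4R$. By \ref{S2} and \eqref{eq:gap},
\[\nu(Y_t)\leq C\sum_{\gamma_1\in\mathcal G,\ |\gamma_1|\leq t+R}e^{-\delta|\gamma_1|}e^{-\kappa(t-|\gamma_1|)}.\]

For $0<\epsilon\leq\kappa/2$ and $T\geq1$, set $I(T)=\int_0^Te^{\epsilon t}\nu(Y_t)\,dt$. In what follows the constants do not depend on $\epsilon$ or $T$. We integrate the previous inequality, and then use the claim, \eqref{eq:EK} and \ref{S2}:
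\[I(T)\leq C\sum_{\gamma\in\mathcal G,\ |\gamma|\leq T+R}e^{-(\delta-\epsilon)|\gamma|}\leq C+C\sum_{a\in S,\ |a|\leq T+C}e^{\epsilon|a|}\nu(aU).\]
Now $e^{\epsilon|a|}=1+\epsilon\int_0^{|a|}e^{\epsilon t}dt$, and the sets $aU$ with $|a|>t$ are disjoint subsets of $Y_t$. Hence, for all $X\geq0$,
\begin{equation}\label{eq:parts}
\sum_{a\in S,\ |a|\leq X}e^{\epsilon|a|}\nu(aU)\leq1+\epsilon I(X).
\end{equation}
Since $\nu(Y_t)$ is non-increasing, $I(T+C)\leq C'I(T)$. Altogether $I(T)\leq C+C\epsilon I(T)$. For small $\epsilon$, the function $I$ is therefore bounded. It follows that $\nu(Y_t)\to0$, and \eqref{eq:parts} gives the exponential moment.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:BM}}

Take $U$ and $S$ from Proposition~\ref{prop:tail}. On $U$, normalise flags by $\pa{p_-}{\hat\xi}=1$, and let $d\tilde\nu=N(\hat\xi)^{\delta/2}d\nu$. This density is bounded above and below. By Fact~\ref{fact:PS} and \eqref{eq:busemann},
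\[\tilde\nu(aA)=\int_A\pa{p_-}{a\hat\xi}^{-\delta/2}\,d\tilde\nu(\xi)\qquad(a\in S,\ A\subset U).\]
Since the sets $aU$ partition $U$ up to a null set, the operator $\mathcal Lf(p)=\sum_{a\in S}\pa{p_-}{ap}^{-\delta/2}f(ap)$, acting on bounded measurable functions on $B^+$, preserves integrals against $\tilde\nu$.

The average $\frac1n\sum_{j<n}\mathcal L^j1$ has the form $\int\pa q\cdot^{-\delta/2}d\lambda_n(q)$, for a measure $\lambda_n$ on the compact set $\Lambda^-$. Integrating against $\tilde\nu$ shows that the masses of the $\lambda_n$, and likewise the functions $\mathcal L^j1$, are bounded above and below. Let $\lambda$ be a weak limit point of $(\lambda_n)_n$. Along a subsequence the averages converge uniformly to
\[h=\int\pa q\cdot^{-\delta/2}\,d\lambda(q),\]
so $\mathcal Lh=h$. As $\pa q{p_x}/\pa q{p_y}=\crr(q,p_-;p_x,p_y)$, we have $|\log h(p_x)-\log h(p_y)|\leq\frac\delta2D(x,y)$.

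Almost every $\xi\in U$ has a unique itinerary $x\in\Sigma^+$, defined by $\xi\in x_0\cdots x_nU$ for all $n$, and then $p_x=\hat\xi$. Let $\mu$ be the normalised image of $h\tilde\nu$ under the itinerary map. It is regular, with weights
\[w_a(x)=e^{-\delta\tau(ax)}h(p_{ax})/h(p_x);\]
the exponential moment comes from Proposition~\ref{prop:tail}. By Proposition~\ref{prop:coded}, $m_\mu$ is exponentially mixing.

It remains to identify $m_\mu$ with the normalised Bowen--Margulis measure, which we do by Hopf's argument. Denote the Bowen--Margulis measure by $m$, and let $f$ be a continuous, compactly supported function on $T^1M$. Let $A_f$ be the set of $\xi\in\Lambda'$ such that the time averages of $f$ along $[o,\xi)$ converge to $\int f\,dm_\mu$. By Fact~\ref{fact:crampon}.2, any other ray ending at $\xi$ gives the same condition. The suspension flow is ergodic, and the law of $p_\omega$ is absolutely continuous with respect to $\nu$. So $\nu(A_f)>0$ by Birkhoff's theorem.

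By Fact~\ref{fact:PS}, the forward time averages of $f$ thus converge to $\int f\,dm_\mu$ on a set of positive $m$-measure. But $m$ is conservative and ergodic, so these averages converge $m$-almost everywhere to $\int f\,dm/m(T^1M)$, understood as $0$ if $m$ is infinite. Taking $f$ with $\int f\,dm_\mu>0$ shows that $m$ is finite. Letting $f$ vary, we conclude that $m/m(T^1M)=m_\mu$.\qed

\end{document}
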